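# The affine Plateau problem: regularity up to the boundary in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the affine Plateau problem classically in every dimension. For smooth, locally uniformly convex data whose Gauss image contains no hemisphere, every maximizer of affine area is smooth and locally uniformly convex up to the boundary, and has the prescribed tangent planes there. For graphs, the first boundary value problem for the affine maximal surface equation has a unique globally smooth solution on any bounded smooth domain.

## §1. Introduction

This paper concerns hypersurfaces of greatest affine area with a given boundary. The problem of finding them goes back to Chern [7]. Its variational formulation, and its solution in the interior for surfaces, are due to Trudinger and Wang [16]. We remove the restriction on the dimension and establish regularity at the boundary.

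Let $n\ge2$. Let $\mathcal M_0\subset\mathbf R^{n+1}$ be a compact connected immersed hypersurface with nonempty boundary $\Gamma$, smooth and locally uniformly convex up to $\Gamma$. As in [16], $S[\mathcal M_0]$ consists of the locally uniformly convex hypersurfaces spanning $\Gamma$ that can be deformed to $\mathcal M_0$ through such hypersurfaces, with Gauss images always contained in that of $\mathcal M_0$. The problem is to maximize
$$A(\mathcal M)=\int_{\mathcal M}K^{1/(n+2)},\qquad \mathcal M\in S[\mathcal M_0],\tag{1.1}$$
where $K$ is the Gauss curvature.

We regard the Gauss image of $\mathcal M_0$ as an immersed domain $\mathcal N$, that is, as the interior of $\mathcal M_0$ with the metric pulled back from $S^n$. It contains no hemisphere if
$$\operatorname{dist}(\nu,\partial\mathcal N)<\pi/2\quad\text{for all }\nu\in\mathcal N.\tag{1.2}$$
This holds in particular under the hypothesis of [16], that the Gauss map does not cover a hemisphere.

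**Theorem A.** *Let $n\ge2$. Problem (1.1) has a solution which is smooth and locally uniformly convex up to $\Gamma$, and tangent to $\mathcal M_0$ along $\Gamma$, if and only if (1.2) holds. Under (1.2), every maximizer in the closure of $S[\mathcal M_0]$ has these properties, and the set of maximizers is compact in $C^\infty$.*

For the graph of a function $u$, the functional is $\int(\det D^2u)^{1/(n+2)}$. Its Euler equation is the affine maximal surface equation
$$u^{ij}w_{ij}=0,\qquad w=(\det D^2u)^{-\theta},\qquad \theta=\frac{n+1}{n+2},\tag{1.3}$$
where $(u^{ij})=(D^2u)^{-1}$. The first boundary value problem prescribes
$$u=\varphi,\qquad Du=D\varphi\qquad\text{on }\partial\Omega.\tag{1.4}$$

**Theorem B.** *Let $\Omega\subset\mathbf R^n$, $n\ge2$, be a bounded smooth domain, and let $\varphi\in C^\infty(\overline\Omega)$ satisfy $D^2\varphi>0$ on $\overline\Omega$. Then (1.3), (1.4) has a unique solution $u\in C^\infty(\overline\Omega)$ with $D^2u>0$ on $\overline\Omega$. It coincides with the generalized maximizer of* [16, Theorem B].

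Theorem A of [16] gives interior smoothness when $n=2$. Interior smoothness of maximizing graphs in all dimensions is treated in the survey [18]; see the account in [9]. Whether the gradient condition in (1.4) is attained was asked in [16, Remark 9.1], where positive affine mean curvature of $\varphi$ was proposed as a hypothesis. Boundary regularity is described as a major open problem in [17], and both questions are listed as open in [9]. Theorem B answers them with no curvature condition on $\varphi$ or $\Omega$.

Global regularity is known for the second boundary value problem, in which $w$ is prescribed instead of $Du$ [17, 6, 10]. The variational method of [16] was carried over to Abreu's equation by Zhou [19]. The affine Bernstein theorem, proved for $n=2$ in [15], has recently been announced for $3\le n\le9$, together with a counterexample for $n=10$ [12, 13]. We use no Bernstein theorem, and the dimension ten plays no role here.

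The difficulty in (1.4) is that $\det D^2u$ is unknown on the boundary. We estimate it by the maximum principle, using comparison functions that depend on the gradient. A linear precedent is the Miranda–Agmon maximum principle for the biharmonic equation [1].

Let $V$ be the height of the graph above the envelope of the prescribed tangent planes, and let $t$ be a parameter along the rulings of that envelope. The quantities
$$r=\frac{t\,\partial_tV}{V}-1,\qquad m=\frac{V}{t^2\det D^2u}$$
equal $1$ and $\frac12$ on the boundary. Up to small errors, we prove in turn
$$2mr\ge1,\qquad m\ge\max\{\tfrac12,\tfrac r4\},\qquad me^r\le\tfrac53,\qquad me^r\le\tfrac e2 .$$
The first and last inequalities force $(r,m)\to(1,\frac12)$ at a Hölder rate, and this gives a $C^{2,\alpha}$ estimate.

In Section 2 we describe admissible hypersurfaces by support functions and state a regularity theorem for limits of solutions. Section 3 proves strict convexity at the boundary. Section 4 introduces the comparison functions, and the four inequalities are proved in Sections 5 and 6. The regularity theorem is proved in Section 7, and Theorems A and B in Section 8.

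## §2. Admissible hypersurfaces

We write $N=n+2$ and assume (1.2). Extend $\mathcal M_0$ slightly across $\Gamma$. This gives a manifold $\widetilde{\mathcal N}\supset\overline{\mathcal N}$, a local isometry $G:\widetilde{\mathcal N}\to S^n$, and a smooth support function $h_0$ with $\nabla^2h_0+h_0I>0$.

Call a function $h$ on $\widetilde{\mathcal N}$ *convex* if its extension of degree one is locally convex. Its subdifferential $\partial h(\nu)\subset\mathbf R^{n+1}$ is the set of points of the corresponding hypersurface with normal $G(\nu)$. Let $\mathcal H$ be the set of convex $h$ that equal $h_0$ outside $\mathcal N$.

As in [16, §§3, 7], the inclusion of Gauss images is understood for immersed domains, so that an admissible hypersurface joins convexly to the extension of $\mathcal M_0$. Thus $S[\mathcal M_0]$ and its closure correspond to subsets of $\mathcal H$. On $\mathcal H$ the affine area is
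$$A(h)=\int_{\mathcal N}\big[\det(\nabla^2h+hI)\big]^\theta,$$
with the Hessian taken almost everywhere. It is upper semicontinuous, and on graphs it agrees with $\int(\det D^2u)^{1/N}$ under the Legendre transform [16, Lemmas 2.2, 7.1 and §7].

**Lemma 2.1.** *The set $\mathcal H$ is compact under uniform convergence on $\overline{\mathcal N}$. So is the union of these sets when $h_0$ ranges over a compact family.*

*Proof.* By convexity it suffices to bound $h$. If there is no bound, normalized functions converge to a convex $g\not\equiv0$ that vanishes outside $\mathcal N$. Along geodesics $g''+g\ge0$. If $g$ has a positive maximum at $\nu$, then $g\ge g(\nu)\cos\sigma$ at distance $\sigma<\pi/2$ along a shortest geodesic to $\partial\mathcal N$, which contradicts (1.2). So $g\le0$. By convexity $\{g=0\}$ is then open as well as closed, and $g\equiv0$. $\square$

In particular $A$ has a maximizer in $\mathcal H$.

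**Lemma 2.2.** *Let $h\in\mathcal H$, $\nu_0\in\overline{\mathcal N}$ and $X\in\partial h(\nu_0)$. Let $Z$ be the component of $\{\nu:X\in\partial h(\nu)\}$ containing $\nu_0$. Then $G$ maps $Z$ injectively onto a compact convex subset of an open hemisphere.*

*Proof.* The set $Z$ is closed and locally convex, and it lies in $\overline{\mathcal N}$ because $h_0$ is strictly convex. Shortest paths in $Z$ are therefore geodesics. It suffices to show that $Z$ contains no geodesic of length $\pi$.

Suppose one joins $\nu_1$ to $\nu_2$, and put $g=h-X\cdot G$. The directions at $\nu_1$ whose geodesics reach $\nu_2$ at time $\pi$ form a nonempty open set. Along each of these geodesics,
$$\int_0^\pi(g''+g)\sin\sigma\,d\sigma=g(\nu_1)+g(\nu_2)=0 .$$
Hence $g''+g=0$, and the geodesic stays in $\overline{\mathcal N}$. The set of directions is thus also closed. So every geodesic from $\nu_1$ stays in $\overline{\mathcal N}$ up to time $\pi$, contrary to (1.2). $\square$

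Take $X$ as the origin, and let the hemisphere be the southern one. On a compact convex neighbourhood $Q\subset\mathbf R^n$ of the image of $Z$, we obtain convex functions
$$v(p)=h(p,-1),\qquad v_0(p)=h_0(p,-1).$$
Let $\Omega^*$ be the part of $Q$ corresponding to $\mathcal N$, and translate $p$ so that $\nu_0$ becomes $p=0$. Then $v\ge0$, $\{v=0\}=Z$, and $v=v_0$ outside $\Omega^*$. Fix a small $\varepsilon_0$ with $v>4\varepsilon_0$ on $\partial Q$. We call this a *chart at* $(\nu_0,X)$.

The Legendre transform $u(x)=\max_{p\in Q}(x\cdot p-v(p))$ is convex and Lipschitz on $\mathbf R^n$. Near $x=0$ its graph is our hypersurface. Under this transform, (1.3) becomes the same equation for $v$ with $\theta$ replaced by $1/N$ [16, (7.4)]. A *solution* will mean a smooth solution of either equation with positive definite Hessian.

**Definition.** A function $h\in\mathcal H$ is *approximable* if the following holds in a chart at each $(\nu_0,X)$. There are strictly convex $v_k\in C^1(Q)$ converging uniformly to $v$, and functions $v_{0,k}\to v_0$ in $C^\infty(Q)$, such that $v_k=v_{0,k}$ outside $\Omega^*$ and $v_k$ is a solution in $\overline{\Omega^*}\cap\{v<\varepsilon_0\}$.

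**Theorem 2.1.** *An approximable $h$ is smooth on $\overline{\mathcal N}$, satisfies $\nabla^2h+hI>0$ there, and has $\nabla h=\nabla h_0$ on $\partial\mathcal N$. In each chart, $v_k\to v$ smoothly in a neighbourhood of $0$ relative to $\overline{\Omega^*}$.*

The proof occupies Sections 3 to 7. We write $u_k$ for the Legendre transform of $v_k$, and use three known facts.

**(I)** [16, Lemma 4.1]. If a solution $u$ of (1.3) vanishes on the boundary of a domain, then $\det D^2u$ is bounded above at interior points in terms of $n$, the distance to the boundary, $\sup|u|$ and $\sup|Du|$.

**(II)** [16, Theorem 4.2 and (4.8)], based on [4, 5]. If solutions of (1.3) converge locally uniformly to a strictly convex function, then they converge locally smoothly, and the limit has positive definite Hessian.

**(III)** [3]. Suppose $0<c\le\det D^2u\le C$ in an open set, in the sense of Aleksandrov. Then the contact set of a supporting plane is either a point or has no extreme point in that open set.

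## §3. Strict convexity at the boundary

For a solution $u$ of (1.3) put
$$d=\det D^2u,\qquad \ell=\log d,\qquad \nabla f\cdot\nabla g=u^{ij}f_ig_j,$$
$$\mathcal L=u^{ij}\partial_{ij},\qquad \mathcal L^*=\mathcal L-\nabla\ell\cdot\nabla .$$
With $u^\sharp=x\cdot Du-u$, we have
$$\mathcal L\ell=\theta|\nabla\ell|^2,\qquad \mathcal Lu_i=\ell_i,\qquad \mathcal L^*u_i=0,\qquad \mathcal Lu=\mathcal L^*u^\sharp=n .$$
The first lemma is a quantitative form of [16, Lemma 4.2].

**Lemma 3.1.** *Suppose that in a chart the set $\{p:v_k(p)-x_1\cdot p+u_k(x_1)\le\varepsilon\}$ lies in $\Omega^*\cap\{v<\varepsilon_0\}$. Then $\det D^2u_k(x_1)\ge c\,\varepsilon^{4N}$, with $c$ independent of $k$, $x_1$ and $\varepsilon$.*

*Proof.* Write $u=u_k$ and $\eta=\varepsilon-u^\sharp+x_1\cdot Du-u(x_1)$, so that $\mathcal L^*\eta=-n$. The region $\{\eta>0\}$ is uniformly bounded. Consider the maximum of $B=-\ell+4N\log\eta+b|x|^2$ in this region. There
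$$0\ge\frac{|\nabla\ell|^2}{N}-\frac{\big|\nabla\ell-b\nabla|x|^2\big|^2}{4N}-b\nabla\ell\cdot\nabla|x|^2+2b\sum u^{ii}-\frac{4Nn}{\eta}
\ \ge\ b\sum u^{ii}-\frac{4Nn}{\eta},$$
if $b>0$ is small. Hence $\eta^n\le Cd$ at that point, and so $B\le C$. Now evaluate $B$ at $x_1$. $\square$

The next lemma combines an estimate of Pogorelov type [14] with a volume comparison of the kind used in [3]. We write $x=(x',x_n)$.

**Lemma 3.2.** *Let $u$ be convex on $\mathbf R^n$ with $|Du|\le R$. Suppose that for some $\sigma>0$,*
$$u\ge\sigma+c_0|x'|^2,\qquad u(x',0)\le3\sigma+C_0|x'|^2\qquad\text{in }B_\rho .$$
*Suppose also that the closure of the cap $\{u<\varepsilon x_n\}$ lies in $B_\rho$, and that $u$ is a solution near it. Then, with $C$ depending only on $n,R,c_0,C_0,\rho,\varepsilon$:*

(i) *$d\le C(u^\sharp+6\sigma)/x_n^2$ wherever $u\le\varepsilon x_n/2$;*

(ii) *$x_nu_n\le Cu$ at points of the $x_n$-axis where $u\le\varepsilon x_n/8$.*

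*Proof.* Compare the tangent plane at $x$ with the values $u(\cdot,0)$. This gives $u^\sharp+3\sigma\ge2c_1|D'u|^2$ for some $c_1>0$. So
$$g=u^\sharp+6\sigma-c_1|D'u|^2$$
is positive and comparable to $u^\sharp+6\sigma$. In the cap, $\sigma+|x'|^2\le Cx_n$ and $u^\sharp\le|x'||D'u|+Rx_n$. Hence $g\le Cx_n$ there.

Put $\eta=\varepsilon x_n-u$, and consider the maximum in the cap of
$$B=\ell+n\log\eta-(n-2)\log x_n-\log g .$$
Using $\nabla B=0$, we find
$$0\ge\mathcal LB=\tfrac12|\nabla\log g|^2+(\theta-\tfrac12)|\nabla\ell|^2+\big(\tfrac{n^2}2-n\big)\Big|\nabla\log\frac\eta{x_n}\Big|^2-\frac{n^2}\eta+\frac{2c_1\sum_{i<n}u_{ii}-n}{g}.$$
Here $|\nabla g|^2=u_{YY}$, where $Y=x-2c_1(D'u,0)$. Hadamard's inequality gives $u_{YY}\prod_{i<n}u_{ii}\ge x_n^2d$. Therefore
$$(x_n^2d/g)^{1/n}\le C(1+g/\eta)\le Cx_n/\eta .$$
Thus $B\le C$, which proves (i).

For (ii), let $x_0=te_n$, $H=u(x_0)$ and $p=Du(x_0)$. We may suppose that $tp_n/H$ is large. Put
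$$l=4H(x_n/t-\tfrac12),\qquad S=\{u<l\}.$$
Then $(l-u)(x_0)=H$, and (i) applies in $S$. In $S\cap\{x_n\le2t\}$ we have $|x'|\le C\sqrt H$. Also $|p'|^2\le Ctp_n$, so the tangent plane at $x_0$ shows that $S$ does not reach $\{x_n=2t\}$. Hence
$$S\subset\{|x'|\le C\sqrt H,\ t/2<x_n<2t\}.$$
Since $\int_Sx\cdot D(u-l)=n\int_S(l-u)$, part (i) gives
$$|Du(S)|\le CH|S|/t^2\le CH^{(n+1)/2}/t .$$

On the other hand, $D(u-l)(S)$ contains the convex set
$$\{q:\ q\cdot(x-x_0)<H\text{ for all }x\in\overline S\}.$$
The closure of this set contains $\pm c\sqrt H e_i$ for $i<n$, and also $p-4He_n/t$. Its measure is thus at least $cH^{(n-1)/2}p_n$. Comparing the two estimates gives (ii). $\square$

**Lemma 3.3.** *If $h$ is approximable and $\nu_0\in\partial\mathcal N$, then $\partial h(\nu_0)$ is a single point.*

*Proof.* Work in a chart at $\nu_0$. Near $z=Dv_0(0)$, let $\varphi$ be the Legendre transform of $v_0$, and let $\Omega=Dv_0(\Omega^*)$. Outside $\Omega$ we have $u=\varphi$. Moreover $u$ lies above the tangent planes of $\varphi$ at points of $\partial\Omega$.

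Choose linear coordinates in which $e_n$ is the inner normal at $z$ and $D^2\varphi(z)$ is diagonal. Taking the supremum of these tangent planes gives $u\ge c|x'-z'|^2$ on bounded sets. Hence $\{u=0\}$ is a segment issuing from $z$ in the direction $e_n$.

Suppose the segment is nontrivial, and take the chart at its other endpoint. Then $z=-Le_n$ with $L>0$.

For large $k$, the $u_k$ are solutions in a fixed ball about $0$. Indeed, otherwise there are $x_k\to0$ with $Du_k(x_k)\notin\Omega^*$. A limit $p$ of these gradients satisfies $v_0(p)=0$ and $Dv_0(p)=0$. Since $v_0(0)=0$ and $v_0$ is strictly convex, $p=0$. Then $z=0$, which is false.

On $\partial\Omega$ we have $u\le C|x'|^2$. By convexity the same bound holds near the axis on $\{x_n=-\delta\}$, for small $\delta>0$. Move the origin to $-\delta e_n$. Lemma 3.2 applies to $u_k+2\sigma_k$, where $\sigma_k=\sup|u_k-u|+1/k$, with a fixed small $\varepsilon$. Integrating (ii) along the axis and letting $k\to\infty$, we find that $u$ vanishes beyond the endpoint of the segment. This is a contradiction. $\square$

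## §4. Comparison functions near the boundary

Fix a chart at $\nu_0\in\partial\mathcal N$. By Lemma 3.3, the limit of the $u_k$ is positive away from the origin. Since $v_0\ge c|p|^2$, the set $\{v<\varepsilon_0\}\setminus\Omega^*$ is as small as we please.

Let $\varphi_k$ be the Legendre transform of $v_{0,k}$, and let $\Omega_k=Dv_{0,k}(\Omega^*)$. In a fixed ball about $0$, the function $u_k$ is a solution in $\overline{\Omega_k}$ and equals $\varphi_k$ outside $\Omega_k$. **From now until Section 7 we drop the index $k$.** All constants, neighbourhoods and limits are uniform in large $k$. After a small translation, $0\in\partial\Omega$.

For $z\in\partial\Omega$, let $l_z$ be the tangent plane of $\varphi$ at $z$. Subtract $l_z$ and make a unimodular affine change of variables, so that $z=0$, $e_n$ is the inner normal, and $D^2\varphi(0)=\operatorname{diag}(1,\dots,1,*)$. We call these *coordinates adapted to $z$*. Let $\mathbf e(z)$ be the vector that becomes $e_n$.

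Near the origin write $x=z+t\,\mathbf e(z)$, and set $\underline\varphi(x)=l_z(x)$. The vector $\mathbf e(z)$ is orthogonal to $\partial\Omega$ with respect to $D^2\varphi(z)$. It follows that $D\underline\varphi(x)=D\varphi(z)$, and that $\underline\varphi=\max_{z_1}l_{z_1}$, the maximum being over nearby $z_1\in\partial\Omega$. Moreover
$$D^2\underline\varphi=\sum_{i<n}\omega^i\otimes\omega^i,\qquad \omega^i(\mathbf e)=0,\qquad \omega^1\wedge\dots\wedge\omega^{n-1}\wedge dt=(1+O(t))\,dx .$$
Define
$$V=u-\underline\varphi,\qquad y=\partial_tV,\qquad s=\frac Vt,\qquad r=\frac ys-1,\qquad m=\frac V{t^2d}.$$
The function $V$ is convex in $t$, so $0<s<y\le C$ for $t>0$. At $t=0$ we have $s=0$, $r=1$ and $m=\frac12$. The use of $u-\underline\varphi$ as a barrier is analogous to the use of subsolutions by Guan and Spruck [8].

**Lemma 4.1.** *Near the origin, $r\le C$, $V\ge ct^{M}$ and $d\ge ct^M$ for some $M$.*

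*Proof.* Use coordinates adapted to $z$. For a fixed small $\varepsilon$, the cap $\{u<\varepsilon x_n\}$ lies in $\Omega$ and in a small ball. Apply Lemma 3.2 to $u+\sigma$, and let $\sigma\to0$. Part (ii) gives $r\le C$ where $s<\varepsilon/8$. Elsewhere $r\le C$ because $y\le C$.

We have $t\partial_t\log s=r$, and $V\ge c$ at a fixed positive value of $t$. The bound on $V$ follows.

Finally, apply Lemma 3.1 at $x$ with $\varepsilon=V(x)/2$. The set in that lemma misses $\partial\Omega^*$. Indeed, at $p=D\varphi(z_1)$ its defining function equals $u(x)-l_{z_1}(x)\ge V(x)$. $\square$

For a function $\psi(x,p)$ put
$$\mathcal E[\psi]=u^{ij}(\psi_{x_ix_j}+\theta\psi_{x_i}\psi_{x_j})+2\psi_{x_ip_i}+(2\theta-1)\psi_{x_i}\psi_{p_i}+u_{ij}\big(\psi_{p_ip_j}-(1-\theta)\psi_{p_i}\psi_{p_j}\big),\tag{4.1}$$
evaluated at $p=Du(x)$. Let $\mathcal E_1$ be the same expression with $\theta=1$.

**Lemma 4.2.** *Let $u$ solve (1.3) with any exponent $\theta\in(0,1)$. At an interior local maximum of $-\ell-\psi(x,Du)$ we have $\mathcal E_1[\psi]\ge\mathcal E[\psi]\ge0$. At an interior local minimum, $\mathcal E[\psi]\le0$.*

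*Proof.* Put $\Psi=\psi(x,Du)$. At such a point $D\Psi=-D\ell$, so $\mathcal Lu_i=-\Psi_i$. The chain rule gives
$$\mathcal L(\ell+\Psi)=\mathcal L\Psi+\theta|\nabla\Psi|^2=\mathcal E[\psi]=\mathcal E_1[\psi]-(1-\theta)|\nabla\Psi|^2.\qquad\square$$

In comparison functions we regard $V$ and $s$ as functions of $x$, and
$$y=\mathbf e(z)\cdot(p-D\varphi(z))$$
as a function of $(x,p)$. **In the computation of $\mathcal E$, the operations $\nabla$, $\mathcal L$ and $\partial_t$ are taken with $p$ fixed.** Thus $\partial_ty=0$ there, while $\partial_tV=y$ at the point considered.

We collect the estimates needed for these computations. Put
$$T=\sum_{i<n}|\omega^i|^2,\qquad \kappa=u_{\mathbf{ee}}/d,$$
where covectors are measured by $u^{ij}$. Write $DV=y\,Dt+\xi$, with $\xi=\sum_{i<n}\xi_i\omega^i$, and put $|\xi|_0^2=\sum\xi_i^2$. The arithmetic–geometric mean and Schwarz inequalities give
$$\mathcal LV=n-T,\qquad T\ge(n-1)\big[(1-Ct)\kappa\big]^{1/(n-1)},\qquad |\nabla f|^2\ge\frac{(\partial_tf)^2}{u_{\mathbf{ee}}}.\tag{4.2}$$

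The function
$$z_1\longmapsto\varphi(z_1)-u(x)-Du(x)\cdot(z_1-x),\qquad z_1\in\partial\Omega,\tag{4.3}$$
is nonnegative and has bounded second derivatives. At $z_1=z$ its value is $ty-V$, and its gradient is $-\xi+O(ty)$. Hence $|\xi|_0^2\le Cty$ and $|DV|\le C\sqrt y$.

The functions $z$ and $t$ are affine along the rulings, and $\partial_zy=\partial_z\mathbf e\cdot DV$. Therefore
$$\begin{aligned}
&|\nabla z|\le C\sqrt T, &&|\mathcal Lz|+|\mathcal Lt|\le C(T+\sqrt T\,|\nabla t|),\\
&|\nabla y|\le C\sqrt{yT}, &&|\mathcal Ly|\le C(T+\sqrt{yT}\,|\nabla t|).
\end{aligned}\tag{4.4}$$
Nothing in (4.2)–(4.4) uses Lemma 4.1, so these estimates also hold for the Legendre transform of $u$.

Finally put $\omega^n=\sqrt V\,Dt/t$ and $\Theta=T+|\omega^n|^2$. The Gram matrix of $\omega^1,\dots,\omega^n$ has determinant $(1+O(t))m$, and
$$\sqrt V\,D\log s=r\omega^n+\xi/\sqrt V .$$
Since $r\le C$, (4.4) gives
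$$\frac{V|\nabla y|^2}{y^2}\le Ct\,\Theta,\qquad V\Big(\frac{|\mathcal Lt|}t+\frac{|\mathcal Ly|}y\Big)\le C(s+t)\Theta .\tag{4.5}$$
For $\mu=t+|z-z_1|^2$, or $\mu=t+s+|z|^2$, it also gives
$$V|\nabla\mu|^2\le C\mu^2\Theta,\qquad V|\mathcal L\mu|\le C\mu(1+\Theta),\qquad t|\partial_t\mu|\le C\mu .\tag{4.6}$$

## §5. Lower bounds for $m$

**Lemma 5.1.** *There is $\alpha_0>0$ such that, for $x$ near the origin and $s$ small,*
$$\frac1m+\frac{|\xi|_0^2}V\le2r+C(t+s)^{\alpha_0}.\tag{5.1}$$

*Proof.* The Legendre transform $v$ solves (1.3) with exponent $1/N\le\frac12$, and has boundary data of the same kind. Denote its variables by $t^*,V^*,y^*,d^*$, and put
$$B=\log\frac{(y^*)^2}{2V^*d^*}.$$
Then $B=0$ on the boundary.

Let $p=Du(x)$ be near $0$, and let its foot point on $\partial\Omega^*$ be $D\varphi(z^*)$. In coordinates adapted to $z^*$ we have
$$p=t^*e_n,\qquad y^*=x_n,\qquad V^*=u^\sharp,\qquad d^*=1/d,\qquad u\le t^*x_n .$$
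So Lemma 3.2(i) gives $B\le C$. We claim that
$$B\le C(t^*)^\alpha\quad\text{for some }\alpha>0.\tag{5.2}$$

In proving (5.2) we omit the stars and write $\theta$ for $1/N$. Fix a boundary point $z_1$, and put
$$\mu=t+|z-z_1|^2,\qquad \phi=\log(1+A\mu^\alpha).$$
Then $|\mu\phi'|+|\mu^2\phi''|\le C\alpha\min(1,\phi)$. Fix small $\delta$ and $\alpha$. For large $A$ we have $B\le\phi$ on the boundary of $\{\mu<\delta\}$.

Suppose $B-\phi$ has a positive interior maximum. Apply Lemma 4.2 with $\psi=\log(2V/y^2)+\phi$. Put
$$W=|\nabla V|^2/V,\qquad \sigma=2Vu_{\mathbf{ee}}/y^2,$$
so that $W\ge2/\sigma$ by (4.2). We have $V\le ty$ and $y|\nabla t|\le C\sqrt{ty(W+T)}$. Hence (4.4) gives
$$0\le V\mathcal E\le n-T-\tfrac12W-(1-2\theta)\big(\tfrac12W+\sigma-2\big)+\epsilon\,(1+T+W),$$
where $\epsilon=C(\sqrt t+\alpha\min(1,\phi))$. The expression $\frac12W+\sigma-2$ is nonnegative. Since $\kappa/\sigma=e^B$, (4.2) also gives
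$$T+\tfrac12W\ge(1-Ct)\,n\,e^{B/n}.$$
Thus $\phi<B\le C(\sqrt t+\alpha\phi)$. For small $\alpha$ this implies $\log(1+At^\alpha)\le C\sqrt t$, which is false for large $A$. So $B\le\phi$, and the choice $z_1=z$ proves (5.2).

We return to the variables of $u$. The number $V^*$ is the minimum of (4.3), and it is attained at $z^*$. By Taylor's formula, $|z-z^*|^2\le Cty$, and
$$V^*\le ty-V-\tfrac12|\xi|_0^2+Cty(t+y),\qquad y^*=t\,(1+O(t+y)),\qquad t^*\le C(t+y).$$
Insert these in (5.2), divide by $V$, and use $r\le C$. This gives (5.1). $\square$

**Lemma 5.2.** *Let $\mu=t+s+|z|^2$. As $\mu\to0$,*
$$m\ge(1-o(1))\max\{\tfrac12,\tfrac r4\}.$$

*Proof.* We localize by a perturbation of Omori's type [11]. Let $\Phi(r,m)$ be bounded above for small $\mu$, and let $\Phi_*$ be its upper limit as $\mu\to0$. Choose points with $\mu=\mu_i\to0$ and $\Phi\to\Phi_*$. Put $\alpha_i=|\log\mu_i|^{-1/2}$, and maximize
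$$\Phi-\alpha_i\log(\mu+\mu_i)$$
over a fixed set $\{\mu\le\delta\}$. At the maximum points $\mu\le2\mu_ie^{C/\alpha_i}\to0$ and $\Phi\to\Phi_*$. If $\Phi_*>\Phi(1,\frac12)$, these points are interior.

For the two functions $\Phi$ used below, $-\ell$ is touched from below at these points by
$$\psi=\log\frac{t^2}V+\log m_0+N\log\gamma,\qquad \gamma=\Big(1-\frac{b(r-2)}N\Big)^{-1}.$$
One of the parameters $m_0$, $b$ is constant, and the other is a function of $\alpha_i\log(\mu+\mu_i)$. Thus $m=m_0\gamma^N$ and $\mathcal E[\psi]\le0$ there.

We compute $\mathcal E[\psi]$. Put
$$\lambda=\gamma b(1+r),\qquad J=\lambda^2+4\lambda+2+\frac{\lambda^2}N,\qquad \omega=r\omega^n+\frac\xi{\sqrt V}.$$
The last term of (4.1) vanishes, because $e^{-\psi/N}$ is affine in $p$. If the errors controlled by (4.5) and (4.6) are omitted, the other terms give
$$V\mathcal E=J|\omega|^2-\frac1N\big|(1+\lambda)\omega-\omega^n\big|^2+(1+\lambda)(T-n)-\gamma b\Big[(\lambda+2)r+\frac nN(r-1)\Big].\tag{5.3}$$
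The quadratic part is a form $S$ in $\omega^1,\dots,\omega^n$. Its determinant is $(1+\lambda)^nD$, where
$$D=\frac{Jr^2-((1+\lambda)r-1)^2/N}{1+\lambda}-\frac{J\zeta}{N(1+\lambda)^2},\qquad \zeta=\frac{|\xi|_0^2}V .$$

In both cases below $r\ge1$ and $D\ge c(1+\lambda)$. The form $S$ has $n-2$ eigenvalues equal to $1+\lambda$. The remaining block has trace $O((1+\lambda)^2)$ and determinant $(1+\lambda)^2D$. Hence $S\ge c(1+\lambda)I$.

The omitted errors are $o(1)(1+\lambda)(1+\Theta)$, except in the terms of order $\lambda^2$. In those terms $\omega$ is changed by $o(1)$, which is absorbed by changing $\omega^n$ by $o(1)$, and the constant term is changed by a factor $1+o(1)$. So the errors are relatively small, uniformly in $\lambda$.

By the arithmetic–geometric mean inequality, we obtain the contradiction $\mathcal E>0$ once we know that
$$mD\ge(1+c)\Big(1+\frac{\gamma b}n\Big[r+\frac{2r-1}{1+\lambda}\Big]\Big)^n .\tag{5.4}$$

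*Step 1.* Take $\Phi=-\log m$, which is bounded above by (5.1), and $b=0$. Suppose $\Phi_*>\log2$. In the limit $m<\frac12$ and $\zeta\le2r-1/m$, so $r\ge1/(2m)>1$. Then
$$mD\ge m\Big(2r^2-\frac{(r+1)^2}N\Big)+\frac2N\ge r-\frac{(r-1)^2}{2Nr}>1 .$$
This is (5.4). Hence $\liminf m\ge\frac12$.

*Step 2.* Fix $m_0\in(0.48,\frac12)$, and take
$$\Phi=\frac{r-2}{1-(m_0/m)^{1/N}}.$$
This is bounded by Step 1. Suppose $\Phi_*>2N$. At the maximum points $b=N/\Phi\in(c,\frac12)$ and $r>2$. Using $N\ge4$, $\zeta\le2r+o(1)$ and $\lambda\ge3b$, we find
$$D\ge r^2(\lambda+\tfrac74)-r-o(1)\ge r^2(3b+\tfrac54)-o(1).$$

We have $\gamma=1+\gamma b(r-2)/N$ and $\lambda\ge b(1+r)$, and $(1+x/n)^n\le(1+x/N)^N$ for $x\ge0$. So the $n$-th power in (5.4) is at most
$$\gamma^N\exp\Big(2b+\frac{2r-1}{r+3}\Big)\le\frac m{m_0}\cdot0.46\,r^2\,(1+3.44\,b).$$
Here we used that $r^{-2}e^{(2r-1)/(r+3)}$ is decreasing, and that $e^{2b}$ is convex. For $0\le b\le\frac12$,
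$$0.48\,(3b+\tfrac54)>1.05\cdot0.46\,(1+3.44\,b),$$
so (5.4) holds.

Hence $\Phi_*\le2N$. In the limit this gives
$$m\ge m_0\Big(1-\frac{r-2}{2N}\Big)^{-N}\ge\frac{m_0r}2 .$$
Now let $m_0\to\frac12$. $\square$

## §6. Upper bounds for $m$

Let $\psi=\log t+F(s,y)$, with $F$ affine in $y$. Omit the $x$-derivatives of $y$ and a term $O(tF_y)$ coming from $\operatorname{div}\mathbf e$. Then $\mathcal L(ts)=n-T$ gives
$$t\mathcal E_1=(1-sF_s)\mathcal Lt+F_s(n-T)+t(F_{ss}+F_s^2)|\nabla s|^2+2rsF_{sy}+F_y(1+rsF_s).\tag{6.1}$$

Our model for $F$ is the tangent line at $s$ of the function $\log(K+a/s)$, evaluated at $y$. Here $K\ge0$ and $a>0$ are parameters. Explicitly,
$$f=\log\Big(K+\frac as\Big)-\tau r,\qquad \tau=\frac a{a+Ks}\in(0,1].$$
Put
$$g=\tau(2-\tau),\qquad j=\frac{2(3-3\tau+\tau^2)}{2-\tau}\in[2,3],\qquad P=1+jr-gr^2 .$$
Then
$$sf_s=gr,\qquad s^2(f_{ss}+f_s^2)=-gP,\qquad sf_y=-\tau,\qquad s^2f_{sy}=g .$$
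So, apart from the term in $\mathcal Lt$, the model gives $V\mathcal E_1=\mathcal F$, where
$$\mathcal F=gr(n-T)-gP\,V|\nabla\log s|^2+2gr-\tau(1+gr^2).\tag{6.2}$$

By (4.2), $T\ge n-1+\log\kappa-Ct$ and $V|\nabla\log s|^2\ge r^2m/\kappa$. If $P>0$, maximizing over $\kappa$ gives
$$\mathcal F\le-gr\,(\mathcal B-Ct),\qquad \mathcal B=\log(mrP)+\tau r+\frac1{(2-\tau)r}-2 .\tag{6.3}$$

**Lemma 6.1.** *If $a=\frac53$, $m=\frac a\tau e^{-\tau r}$ and $0<\tau r\le\frac32$, then $P\ge1$ and $\mathcal B\ge\log(1.02/g)$.*

*Proof.* Put $X=\tau r$ and $R=(2-\tau)r$, so that $X\le\min(R,\frac32)$. Then
$$P=1+\tfrac32R+\frac{X^2}{2R}-XR,\qquad \mathcal B=\log\frac{aP}{gE},\qquad E=\frac{e^{2-1/R}}R .$$
Note that $E\le e$ and $E\le4R$.

If $R\le1$, then
$$P=1+\tfrac32R-\tfrac12R^3+\frac{(X-R^2)^2}{2R}\ge1+R .$$
Hence $aP/E\ge\frac{25}{24}$ for $R\le\frac23$, and $aP/E\ge\frac{25}{9e}>1.02$ for $\frac23\le R\le1$.

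If $R\ge1$, then $P$ is decreasing in $X$. For $1\le R\le\frac32$ we get $P\ge1+2R-R^2\ge\frac74$, so $aP/E>1.07$.

For $R\ge\frac32$ we get $P\ge1+\frac9{8R}$. The concavity of $xe^{2-x}$ on $[0,2]$ gives $E\le\frac14e^{3/2}(1+2/R)$. So $aP/E>1.1$. $\square$

**Lemma 6.2.** *Near the origin, $r\ge c$, $m\le C$ and $s\le Ct^c$. Moreover $me^r\le\frac53+o(1)$ as $t\to0$.*

*Proof.* At this stage $s$ is not known to be small near the origin, so we add terms that control the curvature of $\partial\Omega$. Let $C_0$ satisfy $|\mathcal Lt|\le C_0(T+|\nabla t|^2)$. Put
$$C_1=C_0+1,\qquad C_2=nC_1+1,\qquad a=\tfrac53 .$$
For small constants $\varepsilon$ and $\delta$, and with $M$ from Lemma 4.1, let
$$\eta=\delta-t-|z|^2,\qquad K=K_0\,\eta^{-8(M+1)},\qquad \hat r=(1+\varepsilon)\frac ys-1 ,$$
$$\psi=\log t-\sqrt t+\log(1+C_1s)-C_2y+\log\Big(K+\frac as\Big)-\tau\hat r .$$
We shall show that
$$-\ell\le\psi\quad\text{in }\{\eta>0\},\ \text{ for some }K_0\le C.\tag{6.4}$$

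*Step 1. The touching point.* The function $\psi$ increases with $K$ and tends to infinity with it. Since $a>\frac12e^{1+2\varepsilon}$, the inequality in (6.4) is strict near $t=0$, uniformly in $K$. So for each individual solution it holds when $K_0$ is large.

If (6.4) fails, we may decrease $K_0$ until equality first occurs. This gives a sequence of solutions and interior touching points with $K_0\to\infty$ and $\mathcal E_1[\psi]\ge0$.

At these points $1/d\ge cKt$. Lemma 4.1 then gives $t^{M+1}\le C/K$, and hence
$$t^{1/4}\eta^{-2}\to0 .$$
Also $\tau s\le a/K\to0$. We pass to a subsequence along which $\tau$, $s$ and $r$ converge. Then $\tau\to0$ or $s\to0$.

*Step 2. The error terms.* Put
$$\Lambda=1+\frac\tau s,\qquad \Sigma=\Lambda(1+T)+t^{-1/2}|\nabla t|^2 .$$
Regard $\psi$ as a function of $t,s,y,K$. Its first derivatives in $s,y$ are $O(\Lambda)$, and its second derivatives in $s,y$ are $O(\Lambda/s)$. These bounds persist after applying $K\partial_K$. Also $K\psi_K$, $K^2\psi_{KK}$ and $s\Lambda$ are bounded. Furthermore,
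$$|\nabla t|\le t^{1/4}\Sigma^{1/2},\qquad t|\nabla s|\le C\big(s|\nabla t|+\sqrt{tsT}\big),\qquad |\nabla y|\le C\sqrt{sT},$$
$$|\nabla\log K|^2+|\mathcal L\log K|\le C\eta^{-2}(T+|\nabla t|^2).$$
With (4.4), it follows that every term of $t\mathcal E_1$ containing an $x$-derivative of $y$ or $K$ is $O(t^{1/4}\eta^{-2}\Sigma)=o(\Sigma)$.

The summand $-\sqrt t$ in $\psi$ contributes $-\frac34t^{-1/2}|\nabla t|^2$, some terms that are $o(\Sigma)$, and the cross term
$$-\sqrt t\,F_s\,\nabla t\cdot\nabla s=-t^{-1/2}F_s\big(rs|\nabla t|^2+\xi\cdot\nabla t\big)\le Ct^{1/4}\Sigma .$$
Here $F=\psi-\log t+\sqrt t$, and we used $F_s\ge0$.

It remains to evaluate (6.1). Put $\vartheta=C_1s/(1+C_1s)$, so that $c\le1-\vartheta\le1$. We have
$$1-sF_s=1-\vartheta-g\hat r .$$
The term $g\hat r\,\mathcal Lt$ is $o(\Sigma)$, because $\tau/\Lambda\le\min(\tau,s)\to0$. By the choice of $C_1$ and $C_2$,
$$(1-\vartheta)\big[\mathcal Lt+C_1(n-T)\big]-C_2\le-c(1+T)+o(\Sigma).$$
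Discarding other nonpositive terms, we arrive at
$$0\le t\mathcal E_1\le\frac{\widehat{\mathcal F}}s-c\big(1+T+t^{-1/2}|\nabla t|^2\big)+o(\Sigma),\tag{6.5}$$
where
$$\widehat{\mathcal F}=g\hat r(n-T)-g\widehat P\,V|\nabla\log s|^2+(1+\varepsilon)\big[2gr-\tau(1+gr\hat r)\big],$$
$$\widehat P=1+(j-2\vartheta)\hat r-g\hat r^2 .$$

*Step 3. The main term.* We show that $\widehat{\mathcal F}\le-c\tau(1+T)$. This contradicts (6.5), and so proves (6.4).

Let $r_0=1/(20n)$ and $\varepsilon\le r_0$. If $r\le r_0$, then $\widehat P\ge0$ and $\varepsilon\le\hat r\le3r_0$. So directly
$$\widehat{\mathcal F}\le-\varepsilon\tau T-\tfrac12\tau .$$

Now let $r_0\le r\le C$. We set aside the term $-\varepsilon g\hat rT$, and estimate the rest as in (6.3).

If $\tau\to0$, then $\widehat P\ge1-o(1)$ and $m\ge c/\tau\to\infty$. The quantity corresponding to $\mathcal B$ tends to infinity.

Otherwise $s\to0$ and $\vartheta\to0$, and in the limit $m=\frac a\tau e^{-\tau\hat r}$. If $\delta$ is small, Lemma 5.2 gives $m\ge0.249\,r$. Hence
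$$\tau r\,e^{\tau r}\le\frac a{0.249}<\tfrac32e^{3/2},$$
so $\tau r<\frac32$. By Lemma 6.1, the quantity corresponding to $\mathcal B$ is at least $(1-C\varepsilon)\log(1.02/g)-C\varepsilon$, where $C$ does not depend on $\tau$. It has a positive lower bound once $\varepsilon$ is fixed small. This completes the proof of (6.4).

*Step 4. Consequences.* In a smaller neighbourhood of the origin, (6.4) gives
$$me^{\tau r}\le(a+Cs)(1+C_1s)\le C,\qquad 1-\tau\le Cs.\tag{6.6}$$

To bound $r$ below at $x_0=z+t\mathbf e(z)$, suppose that $r$ is small there. Use coordinates adapted to $z$, and put $H=rV$. The function $u-sx_n$ lies between $-H$ and $0$ on the segment $[0,x_0]$, and it is $O(|x'|^2)$ on $\partial\Omega$. By convexity it is $O(H)$ in the box
$$\{|x'|\le\sqrt H,\ \ t/4\le x_n\le3t/4\}.$$
Consequently $d\le CH/t^2=Crs/t$ at some point of the box.

In the box $\underline\varphi=O(H)$, so the variables $s$ and $t$ there are comparable with their values at $x_0$. Then $m\le C$ gives $d\ge cs/t$ throughout the box. Hence $r\ge c$.

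Integrating $t\partial_t\log s=r$ gives $s\le Ct^c$. The last assertion now follows from (6.6). $\square$

**Lemma 6.3.** *There is $\alpha>0$ such that $|r-1|+|2m-1|\le Ct^\alpha$ near the origin.*

*Proof.* By Lemmas 5.2 and 6.2, $e^r\le\frac{10}3+o(1)$. So $c\le r\le\frac54$ near the origin. By Lemmas 5.1 and 6.2, there is $\alpha_1>0$ with $s+t\le Ct^{2\alpha_1}$ and
$$\log(2mr)\ge-Ct^{\alpha_1}.\tag{6.7}$$

Put $B=\log(2m)+r-1$. This function is bounded and vanishes for $t=0$. As in Lemma 5.1, we compare it with
$$\phi=\log(1+A\mu^\alpha),\qquad \mu=t+|z-z_1|^2 .$$
At a positive interior maximum of $B-\phi$, apply Lemma 4.2 with $\psi=\log(t^2/V)-r+\phi$. Up to $\phi$ and a constant, this is our model with $K=0$. So $\tau=g=1$ and $P=1+2r-r^2\ge1$.

By (4.5) and (4.6), the errors in (6.2) are at most $\epsilon(1+\Theta)$, where
$$\epsilon=C\big(t^{\alpha_1}+\alpha\min(1,\phi)\big).$$
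Since $r\ge c$, we have $\Theta\le C(T+V|\nabla\log s|^2)$. So the errors are absorbed by the negative terms of (6.2), and (6.3) gives $\mathcal B\le C\epsilon$.

On the other hand, for $0<r\le\frac54$,
$$\mathcal B=\log(2mr)+\log\Big(1-\frac{(r-1)^2}2\Big)+\frac{(r-1)^2}r\ \ge\ \log(2mr)+\frac{(r-1)^2}{8r},$$
while
$$B=\log(2mr)+r-1-\log r\le\log(2mr)+\frac{(r-1)^2}r .$$
With (6.7) we obtain $\phi<B\le C(t^{\alpha_1}+\alpha\phi)$. This is impossible when $\alpha$ is small and $A$ is large.

Thus $B\le\phi$, and the choice $z_1=z$ gives $B\le Ct^\alpha$. Together with (6.7), this bounds both $r-1-\log r$ and $|\log(2mr)|$ by $Ct^\alpha$. The lemma follows, with $\alpha$ halved. $\square$

## §7. Regularity

We now prove Theorem 2.1, beginning at the boundary. The exponent $\alpha>0$ may decrease from line to line.

Since $t\partial_t\log(V/t^2)=r-1$, Lemma 6.3 gives
$$V=\tfrac12f(z)\,t^2\,(1+O(t^\alpha)),\qquad d=f(z)\,(1+O(t^\alpha)).$$
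Here $c\le f\le C$, because $V$ is bounded above and below at a fixed positive $t$. We also have $|\partial_zV|\le C|\xi|_0\le Ct$. Hence
$$|f(z)-f(z_1)|\le Ct^\alpha+C|z-z_1|/t .$$
Taking $t=|z-z_1|^{1/2}$ shows that $f$ is Hölder continuous.

In coordinates adapted to $z$, put $P_z=\frac12(|x'|^2+f(z)x_n^2)$. Then
$$|u-P_z|\le C|x-z|^{2+\alpha}\quad\text{in }\overline\Omega .$$
On a ball of radius $ct$ about $z+t\mathbf e(z)$, the rescaled solution is therefore close to a uniformly convex quadratic polynomial. By (II), $|D^3u|\le C/t$ at the centre. Interpolation gives $|D^2u-D^2P_z|\le Ct^\alpha$. These estimates and the Hölder continuity of $f$ yield
$$\|u\|_{C^{2,\alpha}}\le C,\qquad D^2u\ge cI,$$
up to the boundary near the origin.

Equation (1.3) has the form
$$u^{ij}u^{kl}u_{ijkl}=\mathcal Q(D^2u)[D^3u,D^3u],$$
with $\mathcal Q$ smooth, and (1.4) is the Dirichlet condition for this elliptic equation. By interpolation, the $C^\alpha$ norm of the right side is at most $C(1+\|u\|_{C^{4,\alpha}})^{1-\alpha/2}$. The local Schauder estimates of [2] therefore bound $u$ in $C^{4,\alpha}$, and then in every $C^k$. This proves the assertions of Theorem 2.1 near $\partial\mathcal N$.

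We restore the index $k$. Let $\nu_0\in\mathcal N$, and take a chart at an exposed point $X$ of $\partial h(\nu_0)$. Since $h$ is smooth and strictly convex near $\partial\mathcal N$, the set $Z$ lies in $\mathcal N$. So we may assume that $\{v\le\varepsilon_0\}\subset\Omega^*$.

Lemma 3.1 gives $\det D^2u_k\ge c$ near $x=0$. Because $X$ is exposed, there is an affine function $l$ with $l(0)>0$ for which $\{u<l\}$ is arbitrarily small. So (I) gives $\det D^2u_k\le C$ near $0$. By (III), $\partial h(\nu_0)=\{X\}$.

This holds for every $\nu_0$. Hence in each interior chart $u$ is strictly convex near $0$, and (II) completes the proof. $\square$

## §8. Proofs of the main theorems

*Proof of Theorem B.* Let $\mathcal M_0$ be the graph of $\varphi$, so that (1.2) holds. We identify $\overline{\mathcal N}$ with $\overline\Omega$, immersed in $\mathbf R^n$ by $p=D\varphi$. On it the Legendre transform $v_0$ of $\varphi$ is single valued and has positive definite Hessian.

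For $0\le\sigma\le1$, consider the transformed equation with the boundary values and boundary gradient of
$$(1-\sigma)\tfrac12|p|^2+\sigma v_0 .$$
It is solvable for $\sigma=0$.

The set of $\sigma$ for which there is a solution on $\overline{\mathcal N}$ is open. Indeed, in the $x$ variables the linearized operator is the second variation of $\int(\det D^2u)^{1/N}$. It has the form
$$\eta\mapsto\partial_{ij}(a^{ij,kl}\eta_{kl}),$$
with $a^{ij,kl}$ negative definite on symmetric matrices, and so it is invertible under Dirichlet conditions. The linearizations in $x$ and in $p$ correspond under $\dot v=-\dot u$. So the implicit function theorem applies.

The set is also closed. Extend a sequence of solutions by their data. By Lemma 2.1 a subsequence converges. Its limit is approximable by definition, and Theorem 2.1 applies.

Thus there is a solution $v$ for $\sigma=1$. The map $Dv$ is an orientation preserving immersion that agrees with the embedding $Dv_0$ on the boundary. By degree theory it is a diffeomorphism onto $\overline\Omega$. The Legendre transform $u$ of $v$ solves (1.3), (1.4).

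Let $\bar u$ be a competitor in the sense of [16]: a locally convex Lipschitz function with boundary values $\varphi$, which stays locally convex when extended by $\varphi$. Let $U^{ij}=d\,u^{ij}$, and let $\mathbf n$ be the outer normal of $\Omega$. The singular part of $D^2\bar u$ is nonnegative. So concavity and integration by parts give
$$A(\bar u)-A(u)\le\frac1N\int_{\partial\Omega}w\,U^{ij}\mathbf n_i\mathbf n_j\,\partial_{\mathbf n}(\bar u-u)\le0 .\tag{8.1}$$
Hence $u$ is a maximizer. The same argument applies to any smooth solution, and the maximizer is unique by [16, Theorem 2.1]. $\square$

**Lemma 8.1.** *Every maximizer $h$ of $A$ in $\mathcal H$ is approximable.*

*Proof.* Work in a chart. We first smooth the data. Let $Y$ be a smooth vector field pointing out of $\Omega^*$ along $\partial\Omega^*$. The function
$$g_\sigma(p)=(v-v_0)(p+\sigma Y(p))$$
vanishes near the complement of $\Omega^*$, and satisfies $D^2g_\sigma\ge-D^2v_0-C\sigma I$. Mollify it on a much smaller scale, multiply by $1-\sqrt\sigma$, and add $v_0$. As $\sigma\to0$ this gives smooth uniformly convex functions $\hat v_k$ on $Q$, equal to $v_0$ outside $\Omega^*$. They converge uniformly to $v$, and their Hessians converge in measure. By Fatou's lemma, $\liminf A(\hat v_k)\ge A(v)$.

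Choose an open set $D^*$ with smooth boundary such that
$$\Omega^*\cap\{v\le\varepsilon_0\}\subset D^*\subset\Omega^*\cap\{v<2\varepsilon_0\}.$$
By Theorem B and the Legendre transform, there is a solution $v_k$ in $\overline{D^*}$ with the boundary values and boundary gradient of $\hat v_k$. Extended by $\hat v_k$, it is $C^1$ and strictly convex on $Q$. By (8.1), $A(v_k)\ge A(\hat v_k)$.

A subsequence converges to a convex function $\tilde v$ that equals $v$ outside $D^*$. By upper semicontinuity, replacing $v$ by $\tilde v$ gives another maximizer. It remains to show that $\tilde v=v$.

Let $u$ and $\tilde u$ be the Legendre transforms, and put $E=\{u\ne\tilde u\}$. If $p\notin\overline{D^*}$, then $\partial v(p)=\partial\tilde v(p)$, and $u=\tilde u$ on this set. It follows that $E$ is bounded and that $(u+\tilde u)/2$ is an admissible competitor. It also follows that every convex perturbation of $u$ or $\tilde u$ with compact support in $E$ is admissible.

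By concavity, $\det D^2u=\det D^2\tilde u$ almost everywhere. The Monge–Ampère measure of a maximizer under compactly supported convex perturbations has no singular part; this is [16, Lemma 2.3], whose proof uses only such perturbations. So $u$ and $\tilde u$ have the same Monge–Ampère measure in $E$, and they agree on $\partial E$. The comparison principle gives $E=\emptyset$. $\square$

*Proof of Theorem A.* Assume (1.2). By Lemma 2.1 there is a maximizer $h\in\mathcal H$. By Lemma 8.1 and Theorem 2.1, every maximizer is smooth on $\overline{\mathcal N}$, satisfies $\nabla^2h+hI>0$, and agrees with $h_0$ to first order on $\partial\mathcal N$.

Its hypersurface is therefore smooth and locally uniformly convex up to $\Gamma$, and tangent to $\mathcal M_0$ along $\Gamma$. The deformation $(1-\sigma)h_0+\sigma h$ shows that it belongs to $S[\mathcal M_0]$. So $\mathcal H$, $S[\mathcal M_0]$ and the closure of $S[\mathcal M_0]$ have the same maximizers. A uniform limit of maximizers is approximable by that sequence itself, so Lemma 2.1 and Theorem 2.1 give compactness in $C^\infty$.

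The converse is the argument of [16, §3]. If (1.2) fails, then $\overline{\mathcal N}$ contains a closed hemisphere. The corresponding part of a smooth solution is a graph over a bounded domain, with vertical tangent planes at its boundary. There $w\to0$. The maximum principle for (1.3) gives $w\equiv0$, which is impossible. $\square$

## §9. Final remarks

*Remark 9.1.* Theorem 2.1 does not use maximality. Under (1.2), the set of all smooth affine maximal hypersurfaces in $\mathcal H$ that are tangent to $\mathcal M_0$ along $\Gamma$ is compact in $C^\infty$. We prove uniqueness only for graphs, where the functional is concave.

*Remark 9.2.* Singular affine maximal hypersurfaces exist for $n\ge3$ [16, Remarks 9.2, 9.3]. By Theorem A, none of these singularities occurs in a maximizer with smooth, locally uniformly convex data.

*Remark 9.3.* In the half-space $\{x_n>0\}$, consider the solutions $\frac12|x'|^2+V(x_n)$ with $V(0)=V'(0)=0$ and $w=1+Kx_n$, where $K\ge0$. They all have the same boundary data, and $me^r$ is unbounded along them when $K>0$. Thus the inequality $me^r\le\frac e2$ can hold only asymptotically at the boundary. The parameter $K$ in Section 6 accounts for these solutions.
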